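# Good tree codes from block codes: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dittmer and Ostrovsky, and independently Wang, recently constructed explicit tree codes of constant rate and constant distance. Both proofs rest on the algebra of Cauchy matrices. We give a simpler construction that uses an arbitrary good linear block code instead. Split the input into logarithmically many tracks, encode track $c$ in blocks of length $2^\ell$, and add the result to check track $5c+\ell$. One extremal choice shows that enough of these summands escape cancellation. The code is defined directly on infinite streams. It can be encoded with $O(1)$ worst-case operations per input bit, on words of logarithmic length.

## 1. Introduction

Time starts at $0$, logarithms are to base 2, and $[a,T)=\{a,\dots,T-1\}$. A map $E:\mathbb F_2^{\mathbb N}\to\Sigma^{\mathbb N}$ is a *tree code of distance $\delta$* if:

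- $E(x)_t$ depends only on $x_0,\dots,x_t$; and
- whenever $x$ and $x'$ first differ at time $a$, and $T>a$, the streams $E(x)$ and $E(x')$ differ in at least $\delta(T-a)$ positions of $[a,T)$.

Its rate is $1/\log|\Sigma|$. If $E$ is linear, it suffices to take $x'=0$ and count nonzero output symbols.

### Previous results

Schulman [Sch96] proved that tree codes of constant rate and distance exist. For depth $n$ and constant distance, Evans, Klugerman and Schulman [EKS94] gave an explicit code of rate $\Omega(1/\log n)$. Cohen, Haeupler and Schulman [CHS18] improved the rate to $\Omega(1/\log\log n)$. At constant rate, explicit constructions reached distance $\Omega(1/\log n)$ [GHK+16], then $\Omega(1/(\log\log n)^2)$ [BCY22], and then $\Omega(1/\log\log n)$ (Yankovitz; see [DO26]).

Dittmer and Ostrovsky settled the problem. Their model is a RAM with unit-cost arithmetic, Boolean operations, shifts and memory access. For inputs of length at most $N$, its words have $\Theta(\log^2(N+2))$ bits.

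> **Theorem** [DO26, Theorem 1]. There is a uniform tree code with an alphabet of size $O(1)$ and constant distance. The symbol at depth $t$ can be computed in $O(t)$ word operations or $O(t^2)$ bit operations. The first $t$ symbols can be computed online in $O(t)$ word operations in total, with $O(\log^2(t+2))$ worst-case word operations per input bit.

Independently, Wang [Wan26] constructed a linear tree code of constant rate and distance that can be encoded and decoded in $\widetilde O(t)$ bit operations. These are the two constructions we know of. Both group the input into packets of $\Theta(\log^2 n)$ bits and form sums of shifted packets with Cauchy coefficients, such as $1/(i-j)$.

### What is new

We give a simpler proof of the Dittmer–Ostrovsky theorem, in a somewhat stronger form.

**Theorem 1.** *There are constants $B$ and $\delta>0$ and an $\mathbb F_2$-linear tree code $E:\mathbb F_2^{\mathbb N}\to(\mathbb F_2^B)^{\mathbb N}$ of distance $\delta$. A single deterministic algorithm computes $E$ online with $O(1)$ worst-case word operations per input bit. Up to time $t$, it uses only numbers of $O(\log(t+2))$ bits.*

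In particular, the first $t$ symbols cost $O(t)$ word operations. With schoolbook arithmetic they cost $O(t\log^2(t+2))=O(t^2)$ bit operations. So Theorem 1 implies every part of the theorem above.

The main new step is Lemma 3. It shows that Cauchy coefficients are unnecessary: any good block code works, and only its minimum distance is used. Packets then need only $O(\log n)$ bits, and there is no large field to choose in advance. This shortens the rest of the proof as well.

| | [DO26] | [Wan26] | This paper |
|---|---|---|---|
| Checks | Cauchy sums over $\mathbb F_p$ | Cauchy sums over $\mathbb F_{2^k}$ | XORs of codewords |
| Distance on packets | root counting, minimum sets, phases | rational interpolation, ordered recovery tasks | one extremal choice |
| Packet length | $\Theta(\log^2 n)$ | $\Theta(\log^2 n)$ | $\Theta(\log n)$ |
| Short windows | search, then a second encoding stage | search, then an extra round of alphabet reduction | one greedy search |
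| Infinite streams | overlapping finite codes | scheduled finite codes | direct |
| Fast encoding | FFT with error analysis, Spielman's code, replay of the input | fast polynomial arithmetic | Spielman's code |

We do not treat decoding, which [Wan26] does, and we do not optimize constants.

### The idea and its sources

The code of [EKS94] has one *layer* for each scale $2^\ell$. That layer sends block encodings of the input blocks of length $2^\ell$. Sending $\log n$ layers side by side costs a factor of $\log n$ in the rate.

We split the input into $\log n$ *tracks* and add layer $\ell$ of track $c$ to check track $5c+\ell$. There are only $O(\log n)$ check tracks, so the rate is constant. To control cancellation, we pick the track $c$ that maximizes $4^c$ times the time elapsed since its first $1$, and the layer whose scale matches that elapsed time. While this layer sends its first nonzero codeword, every other summand on its check track is zero: either its track has not yet started, or its layer is too slow.

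Shifting a contribution by the logarithm of its scale is the idea of [DO26, Wan26]. Sums of shifted binary vectors were used earlier by Yankovitz [Yan25]. The passage from packets to bits, with a separate code for short windows, is standard [EKS94, CHS18, DO26]. Random convolutions as tree codes appear in [Sch96], where they are credited to Rabani. We derandomize them by conditional expectations. Doing a block's work during a gap follows [FS74, DO26].

## 2. Block codes

We import one theorem, which [DO26] also uses. An XOR circuit consists of two-input XOR gates and the constant $0$.

**Spielman's codes** [Spi96, Theorem 19]. *There are constants $R\in\mathbb N$ and $\gamma>0$ such that, given $m\ge1$, one can construct in deterministic time $m^{O(1)}$ an XOR circuit of size $O(m)$ encoding a linear code $\mathbb F_2^m\to\mathbb F_2^{Rm}$ of minimum distance at least $\gamma m$.*

Here messages and codewords are padded with zeros, so that every $m$ is allowed. The usual product construction makes the construction time linear too.

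**Lemma 2.** *There are constants $K\in\mathbb N$ and $0<\varepsilon\le1$ with the following property. For every $h\ge1$ there is a linear map $C_h:\mathbb F_2^h\to(\mathbb F_2^K)^h$ that takes every nonzero message to a word with at least $\varepsilon h$ nonzero symbols. An XOR circuit of size $O(h)$ for $C_h$ can be built in $O(h)$ word operations.*

*Proof.* Fix an integer $d\geq 1$ such that Spielman's circuit is built in time $O(m^d)$. Put $m=\lceil h^{1/d}\rceil$, so that $h\le m^d\le2^dh$. Pad the message to a $d$-dimensional array of side $m$. Encode all lines in the first direction, then all lines in the second, and so on.

This takes $O(m^{d-1})$ copies of one circuit of size $O(m)$, so the size and construction time are $O(h)$. Minimum distances multiply under products, so the distance is at least $(\gamma m)^d\ge\gamma^dh$. The length is $(Rm)^d\le Kh$, where $K=(2R)^d$. Pad the codeword to $Kh$ bits, cut it into $h$ symbols, and take $\varepsilon=\gamma^d/K$. ∎

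The last sentence of Lemma 2 is used only in Section 6. For polynomial-time encoding, any explicit asymptotically good linear code would do.

## 3. A tree code on packets

**Layers.** Let $z$ be a stream of bits, let $\ell\ge0$, and put $h=2^\ell$. Cut time into blocks $[jh,(j+1)h)$ for $j\ge0$. Define a stream $L_\ell z$ over $\mathbb F_2^K$ as follows. It is zero on blocks $0$ and $1$, and

$$\text{block } j+2 \text{ of } L_\ell z\;=\;C_h(\text{block } j \text{ of } z).$$

If $s$ lies in block $j$, then block $j+2$ is contained in $[s+h,s+3h)$. This gives the two properties we need.

- **Delay.** If $z$ is zero before time $s$, then $L_\ell z$ is zero before time $s+2^\ell$.
- **Weight.** If $z(s)=1$, then $L_\ell z$ has at least $\varepsilon2^\ell$ nonzero symbols in $[s,s+3\cdot2^\ell)$.

**Packets and tracks.** Cut the input $x$ into consecutive packets $P_0,P_1,\dots$, where $P_i$ has

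$$b_i=\lceil\log(i+2)\rceil$$

bits. For the rest of this section, time is counted in packets. For $c\ge0$, *track* $c$ is the bit stream $z_c$ in which $z_c(i)$ is bit $c$ of $P_i$. Bits are numbered from $0$, and $z_c(i)=0$ if $c\ge b_i$.

**Checks and labels.** For $e\ge0$, define the check track

$$q_e=\sum_{\substack{c,\ell\ge0\\ 5c+\ell=e}}L_\ell z_c .$$

The symbol $(L_\ell z_c)(i)$ can be nonzero only if $c<b_i$ and $\ell<b_i$. Hence $q_e(i)=0$ for $e\ge6b_i$. The *label* of packet $i$ is

$$Z_i=\bigl(P_i,\;q_0(i),\dots,q_{6b_i-1}(i)\bigr).$$

It is a linear function of $P_0,\dots,P_i$. It has $Mb_i$ bits, where $M=6K+1$. Put $\alpha=\varepsilon/8$.

**Lemma 3.** *Suppose that the first nonzero packet is $P_a$. Then for every $T\ge a$, at least $\alpha(T-a)$ of the labels $Z_i$ with $i\in[a,T)$ are nonzero.*

*Proof.* We use induction on $T$. The case $T=a$ is trivial. For $T>a$, it suffices to find one $s\in[a,T)$ such that at least $\alpha(T-s)$ labels in $[s,T)$ are nonzero, because the induction hypothesis covers $[a,s)$.

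If track $c$ has a $1$ before time $T$, let its *age* $u_c$ be $T$ minus the time of its first $1$. Otherwise let $u_c=0$. In both cases $z_c$ is zero before time $T-u_c$. Some age is positive, and only finitely many are.

**Choose $c$ to maximize $4^cu_c$.** Put $u=u_c$ and $s=T-u$. Then $s\in[a,T)$ and $z_c(s)=1$.

If $u<4$, the single nonzero label $Z_s$ is enough. Otherwise, choose $h=2^\ell$ with

$$4h\le u<8h,$$

and let $J=[s,s+3h)\subseteq[s,T)$. One summand of $q_{5c+\ell}$ is $L_\ell z_c$. Every other summand has one of the following two forms, with $k\ge1$, and vanishes on $J$.

- *The summand $L_{\ell-5k}\,z_{c+k}$.* By maximality, $u_{c+k}\le u/4$. So the track $z_{c+k}$, and hence this summand, is zero before time $T-u/4=s+3u/4\ge s+3h$.

- *The summand $L_{\ell+5k}\,z_{c-k}$.* By maximality, $u_{c-k}\le4^ku<8\cdot4^kh\le32^kh=2^{\ell+5k}$. By the delay property, this summand is zero before time $T-u_{c-k}+2^{\ell+5k}>T$.

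Thus $q_{5c+\ell}=L_\ell z_c$ on $J$. By the weight property, at least $\varepsilon h>\varepsilon u/8=\alpha(T-s)$ labels in $J$ are nonzero. ∎

## 4. Short windows

Windows that meet only a few packets will be protected by a convolution.

**Lemma 4.** *There is a sequence $A_0,A_1,\ldots\in\mathbb F_2^3$ such that, for every $r\ge1$ and every $v\in\mathbb F_2^r$ with $v_0=1$, at least $r/3$ of the sums*

$$y_t=\sum_{s=0}^{t}v_sA_{t-s}\qquad(0\le t<r)$$

*are nonzero. Given $A_0,\dots,A_{r-1}$, the term $A_r$ can be computed in $O(r2^r)$ operations on $O(r)$-bit words.*

*Proof.* Let $w(v)$ be the number of nonzero sums. Let $\Phi_r=\sum_v8^{-w(v)}$, summed over all $v\in\mathbb F_2^r$ with $v_0=1$. This depends only on $A_0,\dots,A_{r-1}$. Take $A_0=(1,0,0)$, so that $\Phi_1=1/8$.

Suppose that $A_0,\dots,A_{r-1}$ are fixed and $A_r$ is uniformly random. Each $v$ has two extensions to length $r+1$. For each extension, the new sum $y_r$ is uniform because $v_0=1$. Therefore

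$$\mathbb E\,\Phi_{r+1}=2\Bigl(\frac18+\frac78\cdot\frac18\Bigr)\Phi_r\le\frac{\Phi_r}{2}.$$

Let $A_r$ be the lexicographically first vector that minimizes $\Phi_{r+1}$. Then $8^{-w(v)}\le\Phi_r\le2^{-r}$ for all $r$ and $v$, so $w(v)\ge r/3$.

A shift register computes each $y_t$ in $O(1)$ word operations. If $v_t=1$, XOR the word that packs the coefficients $A_0,A_1,\dots$ into the register. Then output the register's lowest three bits and shift them out. Running this on all $2^r$ strings, for each of the eight candidates for $A_r$, gives the eight integers $8^{r+1}\Phi_{r+1}$ in $O(r2^r)$ operations. ∎

## 5. The tree code and its distance

From now on, time is counted in input bits. The output at time $t$ is

$$E(x)_t=(Y_t,S_t)\in\mathbb F_2^3\times\mathbb F_2^{MK}.$$

**The first component.** Let $\beta(s)$ be the length of the packet containing time $s$. Put

$$Y_t=\sum_{s\,:\;0\le t-s<\beta(s)}x_sA_{t-s}.$$

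**The second component.** During packets $0$ and $1$, let $S_t=0$. During packet $j+2$, of length $b=b_{j+2}$, send the label $Z_j$: pad it to $Mb$ bits, encode it with $C_{Mb}$, and output $M$ symbols at each of the $b$ times. If $Z_j\ne0$, the codeword has at least $\varepsilon Mb$ nonzero symbols. So $S_t\neq0$ for at least $\varepsilon b_{j+2}$ times $t$ in that packet.

The map $E$ is linear, $E(x)_t$ depends only on $x_0,\dots,x_t$, and each symbol has $B=3+MK$ bits.

**Lemma 5.** *The code $E$ has distance $\delta=\alpha\varepsilon/(8\kappa)$, where $\kappa=1+\lceil\log(2/\alpha)\rceil$.*

*Proof.* Let the first $1$ of $x$ be at time $a$, in packet $i$. Let $T>a$, and let time $T-1$ lie in packet $n$.

*Case 1: $n\le i+2$.* Since $b_{i+1}\le b_{i+2}\le b_i+1$, we have $T-a\le3b_i+2\le5b_i$. So $r=\min(T-a,b_i)$ is at least $(T-a)/5$. Packet lengths are nondecreasing, so for $t\in[a,a+r)$ we have $Y_t=\sum_{s=a}^tx_sA_{t-s}$. By Lemma 4, the number of these $Y_t$ that are nonzero is at least

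$$r/3\ge(T-a)/15\ge\delta(T-a).$$

*Case 2: $n=i+2+m$ with $m\ge1$.* The window meets $m+3$ packets, so $T-a\le4mb_n$. Let

$$G=\{j\in[i,i+m):Z_j\ne0\}.$$

By Lemma 3, $|G|\ge\alpha m$. These labels are sent during packets $i+2,\dots,n-1$, which lie entirely within $[a,T)$.

It remains to check that the packets carrying them are not too short. Each of the $\lceil|G|/2\rceil$ largest elements $j$ of $G$ satisfies $j\ge i+\alpha m/2-1$. Hence $j+4\ge\frac\alpha2(i+m+4)=\frac\alpha2(n+2)$. Taking logarithms gives

$$b_n\le b_{j+2}+\lceil\log(2/\alpha)\rceil\le\kappa\,b_{j+2}.$$

So the number of $t\in[a,T)$ with $S_t\ne0$ is at least

$$\frac{\alpha m}{2}\cdot\frac{\varepsilon b_n}{\kappa}\ \ge\ \frac{\alpha\varepsilon}{8\kappa}\,(T-a).\qquad∎$$

## 6. Encoding in constant time per bit

The encoder performs four tasks. Each takes $O(1)$ word operations per arriving bit. Longer computations run in the background, a constant number of steps at a time, each in its own fresh segment of memory.

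**(a) The convolution.** Compute $Y_t$ with the shift register from Lemma 4. During a packet of length $b$, use the word that packs $A_0,\dots,A_{b-1}$.

**(b) The next coefficient.** The term $A_b$ is first needed when packets reach length $b+1$. It costs $O(b2^b)$ operations. Spread this work over the $2^{b-1}$ packets of length $b$, which contain $b2^{b-1}$ bits in total.

**(c) The layers.** As packet $i$ arrives, store it as the word

$$W_i=\sum_cz_c(i)\,2^{5c}.$$

Let $h=2^\ell$. Evaluating the circuit for $C_h$ on a block of $h$ such words, using bitwise XOR, encodes all tracks at once. For each packet index $i$ in the block where this codeword belongs, we obtain a $K$-tuple of words $V_{\ell,i}$. Their bits in position $5c$ form the symbol $(L_\ell z_c)(i)$, and their bits in positions not divisible by $5$ are zero. For $i<2h$, take $V_{\ell,i}=0$.

By Lemma 2, building and evaluating the circuit costs $O(h)$ operations per block. The encoding of block $j$ is not needed before block $j+2$. So we compute it during the $h$ packets of block $j+1$, using $O(1)$ operations per packet.

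During packet $i$, only the layers with $2^\ell\le i$ have work to do, and they all satisfy $\ell<b_i$. Let layer $\ell$ take its turn when bit $\ell$ of the packet arrives.

**(d) The labels.** During packet $i+1$, compute the $K$-tuple of words

$$\bigoplus_{\ell<b_i}2^\ell\,V_{\ell,i},$$

where multiplication by $2^\ell$ is a left shift. Their bits in position $e$ form exactly $q_e(i)$. Unpack them to obtain $Z_i$, and encode it with $C_{Mb_{i+2}}$. This costs $O(b_i)$ operations, spread over $b_{i+1}\ge b_i$ arrivals. The codeword is then ready to be sent during packet $i+2$.

The computations begun by time $t$ need $O(t+1)$ words of memory in total. Every value and address that they use has $O(\log(t+2))$ bits. Nothing depends on the length of the stream. Together with Lemma 5, this proves Theorem 1. ∎
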